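\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{eg}{Example}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\sO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
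\DeclareMathOperator{\sHom}{{\mathcal H}\!{\it om}}
\DeclareMathOperator{\sEnd}{{\mathcal E}\!{\it nd}}

\begin{document}

\title{Filtered deformations of K3 algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A generic noncommutative projective plane can be rebuilt from its
anticanonical curve, and this is how such planes are classified. We carry out
the corresponding classification one dimension higher. We consider the
noncommutative Fano threefolds generated by a geometric helix of period four,
a class which includes the noncommutative projective $3$-spaces, and determine
those that contain a smooth anticanonical K3 surface, possibly twisted by a
Brauer class. Up to mutation, there are exactly ten irreducible families. Four
of them contain $\P^3$, the quadric, $V_5$ and $V_{22}$. The general members of
the other six are orders on singular Fano threefolds, with Brauer classes of
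order $2$, $2$, $3$, $3$, $4$ and $6$. The proof turns the existence of the
threefold into a relation among four spherical twists, and decides that
relation using an ideal quadrilateral in the space of stability conditions.
\end{abstract}

\tableofcontents

\section{Introduction}

The classification of noncommutative projective planes \cite{ATV,BP} rests on
the fact that such a plane contains a commutative anticanonical curve,
generically smooth, from which it can be recovered. Rains \cite{Rains} put the
recovery step in a general form. A vector bundle $V$ on an elliptic curve and an
autoequivalence $\Psi$ of its category of sheaves determine a graded algebra
\begin{equation}\label{eq:B}
B_{V,\Psi}=\bigoplus_{k\in\Z}\Hom(V,\Psi^kV),
\end{equation}
and one asks for its filtered deformations, or equivalently for the graded
algebras $A$ with a regular central element $f$ of degree $1$ such that
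$A/fA\cong B_{V,\Psi}$. Rains constructed such deformations from
noncommutative del Pezzo surfaces, and pointed out that repeating the process
leads to algebras on Fano threefolds.

Much less is known about noncommutative threefolds. Even for projective space
there is no classification, although Pym \cite{Pym} has classified the
Calabi--Yau deformations of the commutative one. The purpose of this paper is
to settle the case which corresponds to that of a smooth cubic curve, namely
the case in which the threefold contains a smooth anticanonical surface. We
thus replace the elliptic curve in \eqref{eq:B} by a K3 surface $S$, and call
the result a \emph{K3 algebra}. A K3 surface has a large Brauer group, and it
will be essential to let $V$ be twisted by a class $\alpha$ in that group.

Projective space is not the only Fano threefold with a full exceptional
collection of the minimal length four. There are also the quadric, the quintic
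del Pezzo threefold $V_5$, and the threefolds $V_{22}$ of genus $12$. It is no
harder to treat all such ``minifolds'' \cite{GKMS,LO} at once. For us, a
noncommutative minifold is a category $\cX$ generated by a geometric helix of
period four whose anticanonical algebra $A$ has cubic growth. By \cite{BP},
geometric helices of period four are the same as Koszul Artin--Schelter regular
$\Z$-algebras of dimension four. An anticanonical K3 surface in $\cX$ is a
regular central element $f\in A_1$ such that $A/fA$ is a K3 algebra. Nothing is
assumed about the Picard rank of $S$, the class $\alpha$, or the automorphism of
$S$ underlying $\Psi$.

Our main result (Theorems \ref{thm:main} and \ref{thm:center}) is that
\emph{up to mutation, the pairs $(\cX,f)$ form exactly ten families, each
irreducible of dimension $19$.} In every case, $\Psi$ is the tensor product
with an ample line bundle $L$, and $\cX$ is the derived category of an order on
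a Gorenstein Fano threefold $Z\supset S$ with isolated canonical singularities.
For the very general member of a family, the Picard group of $S$ is generated
by a class $H$ with $H^2=2n$, and $\alpha$ has order $r$, as follows.
\begin{center}
\begin{tabular}{ccccl}
$n$&$r$&$L$&$(-K_Z)^3$&the family contains\\ \hline
2&1&$4H$&64&$\P^3$\\
2&2&$2H$&16&Clifford algebras on quartic double solids\\
2&4&$H$&4&orders on quartic threefolds\\
3&1&$3H$&54&the quadric\\
3&3&$H$&6&orders on intersections of a quadric and a cubic\\
5&1&$2H$&40&$V_5$\\
5&2&$H$&10&orders on threefolds of genus $6$\\
11&1&$H$&22&$V_{22}$\\
1&3&$2H$&8&orders on threefolds of genus $5$\\
1&6&$H$&2&orders on sextic double solids
\end{tabular}
\end{center}
Families with the same $n$ have the same Euler form. In particular, there are
exactly three families of noncommutative projective $3$-spaces with a smooth
anticanonical K3 surface.

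The reason for the noncommutative families is a simple one. The bundles
$\sO(i)$ on a quartic surface span a sublattice of index $4$ in its saturation
in the Mukai lattice. Each intermediate lattice is the full algebraic Mukai
lattice of some twisted K3 surface, and that surface has bundles with the same
Euler pairings as the $\sO(i)$. We show that four such bundles come from a
threefold exactly when the product of their spherical twists is
$({-}\otimes L^{-1})[2]$. We then show that this relation can be read off from
the lattice, and survives the passage to a smaller one.

Several of the ingredients have a history. Helices of period four were studied
numerically by Nogin \cite{Nogin}, and the link between the four classical
minifolds and the Fricke groups of level $2$, $3$, $5$, $11$ is due to
Golyshev \cite{Golyshev}. Loginov and Orlov \cite{LO} have recently studied
noncommutative minifolds of dimension three, and constructed examples of a
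fifth numerical type, of degree $72$. That is also the degree $r^2L^2$ of our
families with $n=1$, and we make no claim of novelty for the list of five
numerical types. Deducing relations between autoequivalences from loops in a
space of stability conditions is an idea of Bridgeland \cite{Br,BB}. For
helices on elliptic curves and the regular algebras attached to them, see
\cite{BP,CN}.

We should also say what is not proved here. The anticanonical surface is
assumed to be commutative up to a Brauer class, and we do not deduce this from
homological smoothness. We say nothing about minifolds that have no smooth
anticanonical surface, or about helices of longer period. Finally, we do not
determine the singularities of $Z$ beyond showing that they are isolated and
canonical.

Section 2 contains the definitions, and shows that the center of an untwisted
K3 algebra lifts to every filtered deformation. In Section 3 we translate
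minifolds with an anticanonical K3 surface into relations between spherical
twists, and reduce to Picard rank one. Section 4 classifies the possible Mukai
vectors by means of Fuchsian groups, leaving twelve candidates. In Section 5 we
show that ten of them occur and two do not, and Section 6 assembles the
classification.

\section{Filtered deformations}

We work over $\C$. A twisted K3 surface is a smooth projective K3 surface $S$
together with a Brauer class $\alpha$, and a \emph{bundle} on $(S,\alpha)$ is a
locally free $\alpha$-twisted sheaf. Every autoequivalence of $\coh(S,\alpha)$
lies over an automorphism of $S$, and it is the tensor product with a line
bundle when that automorphism is trivial \cite{CS}.

\begin{defn}
Let $V$ be a bundle on $(S,\alpha)$ and $\Psi$ an autoequivalence of
$\coh(S,\alpha)$. Suppose that for every coherent $M$ and all $k\gg0$, the sheaf
$\Psi^kM$ is generated by $V$ and $\Ext^{>0}(V,\Psi^kM)=0$. Then we call
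$B_{V,\Psi}$ a \emph{K3 algebra}. If $\Psi={-}\otimes L$, we write $B_{V,L}$
and call the algebra \emph{untwisted}, whether or not $\alpha$ is trivial.
\end{defn}

In the untwisted case the condition just says that $L$ is ample. In general,
\cite[Thm.~4.5]{AZ} shows that $B_{V,\Psi}$ is right Noetherian and that
$\qgr B_{V,\Psi}\cong\coh(S,\alpha)$, where $\qgr$ denotes finitely generated
graded modules modulo finite-dimensional ones.

The argument for the next statement is the one used for elliptic curves in
\cite[\S2]{Rains}, where it is credited to Hayashi.

\begin{prop}\label{prop:lift}
Let $A$ be a nonnegatively graded algebra with a regular central element $f$ of
degree $1$ such that $A/fA\cong B_{V,L}$. Then the center $R$ of $A$ satisfies
$R/fR\cong\bigoplus_kH^0(S,L^k)$.
\end{prop}

\begin{proof}
The algebra $B=B_{V,L}$ is the ring of global sections of an Azumaya algebra on
the ${\mathbb G}_m$-torsor $S^+$ of $L$, and its center is
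$\bar R=\bigoplus_kH^0(S,L^k)$. A derivation of $B$ which kills $\bar R$ is
locally the commutator with a unique traceless section, and is therefore inner.

Suppose that every homogeneous element of $\bar R$ has a lift which is central
modulo $f^k$. This is true for $k=1$. For such a lift $a$, the map
$f^{-k}[a,{-}]$ induces a derivation $D_a$ of $B$. For two such lifts we have
$D_a(\bar b)=-D_b(\bar a)$, so this expression depends only on $\bar a$ and
$\bar b$. It defines an alternating biderivation of $\bar R$ of degree $-k$,
that is, a bivector of weight $-k$ on $S^+$. Such bivectors are the sections of
an extension of $\wedge^2T_S\otimes L^{-k}$ by $T_S\otimes L^{-k}$. Neither
bundle has a nonzero section, since $\wedge^2T_S$ is trivial, $L^k$ is
effective and $H^0(T_S)=0$. Thus $D_a$ kills $\bar R$, so that
$D_a=[\bar c,{-}]$ with $\deg(c)=\deg(a)-k$, and $a-f^kc$ is central modulo
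$f^{k+1}$. The corrections vanish once $k>\deg(a)$, so we arrive at a central
lift. Finally, $R\cap fA=fR$ because $f$ is regular.
\end{proof}

We now describe the deformations of interest. Let $\cX$ be a proper
pretriangulated dg category with a full exceptional collection
$(E_0,E_1,E_2,E_3)$, and write its Serre functor as $\theta[3]$. Setting
$E_{i-4}=\theta E_i$ extends the collection to a \emph{helix}
$(E_i)_{i\in\Z}$, any four consecutive terms of which form a full exceptional
collection. The helix is \emph{geometric} if $R\Hom(E_i,E_j)$ is concentrated
in degree $0$ for all $i\le j$. With $E=E_0\oplus\cdots\oplus E_3$, the
anticanonical algebra is
\[
A=\bigoplus_{k\ge0}\Hom(E,\theta^{-k}E).
\]
For a geometric helix, $\cX\cong D^b(A_0)$ and $A$ has global dimension $4$. If
$A$ is right Noetherian, then ${-}\otimes^L_{A_0}A$ gives an equivalence
$\cX\cong D^b(\qgr A)$, under which $\theta^{-1}$ is the shift of grading
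\cite{BP,Mi,MM}.

\begin{defn}
A \emph{noncommutative minifold} is a category $\cX$ with a geometric helix as
above, such that $\dim A_k$ grows like $k^3$. An \emph{anticanonical K3
surface} in $\cX$ is a regular central element $f\in A_1$, taken up to scalars,
such that $A/fA$ is a K3 algebra.
\end{defn}

Thus $A$ is the Rees algebra of a filtered deformation of a K3 algebra. It is
right Noetherian, since $A/fA$ is.

\section{Helices on K3 surfaces}

Recall that $V\in D^b(S,\alpha)$ is \emph{spherical} if
$R\Hom(V,V)\cong\C\oplus\C[-2]$. The twist
\[
T_VM=\operatorname{cone}\bigl(R\Hom(V,M)\otimes V\to M\bigr)
\]
is then an autoequivalence, with $T_VV\cong V[-1]$. We write $T_i$ for
$T_{V_i}$. The following is a form of a well-known calculation; compare
\cite{AA}.

\begin{lem}\label{lem:bar}
Let $V_0,\dots,V_3$ be spherical bundles such that $R\Hom(V_i,V_j)$ is
concentrated in degree $0$ for $i<j$. Let $V$ be their sum, let $A_0=\End(V)$,
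and consider the functor $\iota={-}\otimes^L_{A_0}V$ from $D^b(A_0)$ to
$D^b(S,\alpha)$, with right adjoint $\iota_*=R\Hom(V,{-})$. Then there are
distinguished triangles of functors
\begin{equation}\label{eq:triangles}
\theta\to\mathrm{id}\to\iota_*\iota\to,\qquad\qquad
\iota\iota_*\to\mathrm{id}\to T_0T_1T_2T_3\to,
\end{equation}
and $T_0T_1T_2T_3\,\iota\cong\iota\,\theta[2]$.
\end{lem}

\begin{proof}
By Serre duality, $A_0$ is triangular, $\Ext^1(V,V)=0$, and
$\Ext^2(V,V)\cong A_0^*$ as a bimodule. The cone of $A_0\to R\Hom(V,V)$ is thus
$A_0^*[-2]$, which represents $\theta[1]$. For the second triangle, compute
$\iota\iota_*M$ with the reduced bar resolution of $A_0$. The cone of the
counit is then the total complex of $M$ and the terms
\[
R\Hom(V_{i_k},M)\otimes\Hom(V_{i_{k-1}},V_{i_k})\otimes\cdots\otimes
\Hom(V_{i_0},V_{i_1})\otimes V_{i_0},\qquad i_0<\cdots<i_k.
\]
The same complex is obtained by expanding the four cones in $T_0T_1T_2T_3M$.
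The last claim follows by applying the octahedral axiom to
$\iota\to\iota\iota_*\iota\to\iota$, whose composition is the identity.
\end{proof}

\begin{prop}\label{prop:necessary}
Let $f$ be an anticanonical K3 surface in $\cX$, with $A/fA\cong B_{V,\Psi}$,
and let $V=V_0\oplus\cdots\oplus V_3$ be the decomposition given by the
idempotents of $A_0$. Then the $V_i$ satisfy the hypotheses of Lemma
\ref{lem:bar}, and $T_0T_1T_2T_3\cong\Psi^{-1}[2]$.
\end{prop}

\begin{proof}
Write $B=A/fA$. The functor ${-}\otimes^L_AB$ from $D^b(\qgr A)$ to
$D^b(\qgr B)$ is identified with $\iota={-}\otimes^L_{A_0}V$, and its right
adjoint is restriction of scalars. The resolution $0\to A(-1)\to A\to B\to0$
gives triangles
\begin{equation}\label{eq:restrict}
R\Hom(E_i,E_{j-4})\xrightarrow{\ f\ }R\Hom(E_i,E_j)\to
R\Hom(\iota E_i,\iota E_j)\to,
\end{equation}
from which the hypotheses of the lemma follow. Since $f$ is regular and
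central, $B\otimes^L_AB$ has only one higher homology group, namely the
bimodule $B(-1)$ in homological degree $1$. The cone of
$\iota\iota_*\to\mathrm{id}$ is therefore $\Psi^{-1}[2]$.
\end{proof}

Let $\tilde H(S,\alpha)$ be the twisted Mukai lattice \cite{HS,Yo}. It is even
and unimodular of signature $(4,20)$, and Mukai vectors satisfy
$\langle v(M),v(M')\rangle=-\chi(M,M')$. Its algebraic part $N(S,\alpha)$ has
signature $(2,\rho)$, where $\rho$ is the Picard rank. Let $p$ be the class of
a point, so that $\rk(v)=-\langle v,p\rangle$ and $p^\perp/\Z p=H^2(S,\Z)$. A
\emph{root} is a vector of square $-2$. The vector $v_i=v(V_i)$ is a root, and
$T_i$ acts as the reflection $s_i$ in it. We let $N$ be the saturation of the
lattice spanned by $v_0,\dots,v_3$.

\begin{lem}\label{lem:lattice}
In the situation of Proposition \ref{prop:necessary}, the lattice $N$ has rank
$3$ and signature $(2,1)$, and contains $p$. Moreover, $\Psi\cong{-}\otimes L$
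for an ample line bundle $L$, and the image of $N\cap p^\perp$ in $H^2(S,\Q)$
spans $\Q\,c_1(L)$.
\end{lem}

\begin{proof}
The matrix $\chi(E_i,\theta^{-k}E_j)$ has nonnegative entries with sum
$\dim A_k$. Hence the norm of $\theta^{-k}$ on $K_0(\cX)\cong\Z^4$ grows like
$k^3$. It follows that $\theta$ is a single Jordan block, and positivity shows
that its eigenvalue is $1$. We have
$\chi(\iota a,\iota b)=\chi(a,(1-\theta)b)$, and the radical of this form is the
line $\ker(1-\theta)$. The class of $\iota_*\sO_x$ is nonzero and
$\theta$-invariant, so spans that line, and the Mukai vector of
$\iota\iota_*\sO_x$ is $p-\Psi^{-1}p=0$. Thus $N$ is nondegenerate of rank $3$,
and $\Psi$ acts on it as a single unipotent block. By Proposition
\ref{prop:necessary}, $\Psi$ acts trivially on $N^\perp$.

Let $\nu=\log\Psi$, and choose $i$ with $\nu^2v_i\ne0$. Then $v_i$ and
$\nu^2v_i$ span a hyperbolic plane in $N_\Q$, with orthogonal complement
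spanned by $\nu v_i$. For $k>0$, \eqref{eq:restrict} gives
\[
0\le\chi(V_i,\Psi^kV_i)=2+\tfrac12k^2\langle\nu v_i,\nu v_i\rangle,
\]
so the signature is $(2,1)$. The projection of $p$ to $N_\Q$ is
$\Psi$-invariant, and thus isotropic. Its projection to $N_\Q^\perp$ is then
also isotropic, and it lies in the negative definite space
$(N^\perp\cap N(S,\alpha))_\Q$, so vanishes. Hence $p\in N$. It follows that
$\Psi$ acts trivially on $p^\perp/\Z p$. An automorphism of a K3 surface acting
trivially on $H^2$ is the identity, so $\Psi\cong{-}\otimes L$. Finally,
$\nu v_i$ maps to $\rk(V_i)c_1(L)$.
\end{proof}

This leads to the following definition, which makes no reference to a threefold.

\begin{defn}
A \emph{K3 helix} consists of a twisted K3 surface $(S,\alpha)$, an ample line
bundle $L$, and spherical bundles $(V_i)_{i\in\Z}$ with $V_{i+4}=V_i\otimes L$,
such that
\begin{equation}\label{eq:R}
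T_0T_1T_2T_3\cong({-}\otimes L^{-1})[2].
\end{equation}
We identify K3 helices related by an equivalence of the categories
$\coh(S,\alpha)$.
\end{defn}

Since $T_{i+4}$ is the conjugate of $T_i$ by ${-}\otimes L$, the relation
\eqref{eq:R} implies the same relation for any four consecutive twists. No
vanishing of $\Ext$ groups is assumed. It comes for free, by a counting of
cohomological degrees like the one used for helices of sheaves in \cite{BP}.

\begin{lem}\label{lem:koszul}
In a K3 helix, fix $j$ and set $K_k=T_{j-k}\cdots T_{j-1}V_j[-k]$ for
$0\le k\le3$. Then the $K_k$ are bundles, $K_3\cong V_{j-4}$, and there are
exact sequences
\begin{equation}\label{eq:koszul}
0\to K_k\to\Hom(V_{j-k},K_{k-1})\otimes V_{j-k}\to K_{k-1}\to0,
\qquad1\le k\le3.
\end{equation}
Moreover, $\Ext^{>0}(V_i,V_j)=0$ for all $i<j$.
\end{lem}

\begin{proof}
The relation gives
$T_{j-3}T_{j-2}T_{j-1}V_j\cong T_{j-4}^{-1}V_{j-4}[2]\cong V_{j-4}[3]$. The twist
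in a sheaf takes $D^{\ge0}$ into $D^{\ge-1}$, and its inverse takes $D^{\le0}$
into $D^{\le1}$. Starting from $K_0$ we find $K_k\in D^{\ge0}$, and starting
from $K_3$ we find $K_k\in D^{\le0}$. So each $K_k$ is a sheaf. The triangle
\[
K_k\to R\Hom(V_{j-k},K_{k-1})\otimes V_{j-k}\to K_{k-1}\to
\]
then shows that $R\Hom(V_{j-k},K_{k-1})$ is concentrated in degree $0$. This
gives \eqref{eq:koszul}, and shows inductively that $K_k$ is locally free.

We prove the vanishing by induction on $j-i$. If $k=j-i\le3$, we have just seen
that $\Ext^{>0}(V_i,K_{k-1})=0$, and the sequences \eqref{eq:koszul} together
with the inductive hypothesis carry this down to $K_0=V_j$. If $j-i\ge4$,
splice the three sequences into a resolution of $V_j$. The last term $V_{j-4}$
sits in degree $-3$, so contributes nothing to $\Ext^{>0}(V_i,V_j)$, and the
other terms contribute nothing by induction.
\end{proof}

\begin{thm}\label{thm:dictionary}
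Restriction to the anticanonical surface gives a bijection between isomorphism
classes of noncommutative minifolds with an anticanonical K3 surface and K3
helices.
\end{thm}

\begin{proof}
Proposition \ref{prop:necessary} and Lemma \ref{lem:lattice} produce a K3 helix
from $(\cX,f)$. The helix determines $\cX=D^b(\End V)$ and $\iota$. It also
determines $f$ up to a scalar, as the fiber of $\mathrm{id}\to\iota_*\iota$.

Conversely, suppose given a K3 helix. By Lemma \ref{lem:koszul}, we may apply
Lemma \ref{lem:bar}. Let $\cX=D^b(A_0)$, with the helix generated by the
indecomposable projective modules, and let $f:\theta\to\mathrm{id}$ be the
morphism in \eqref{eq:triangles}. By \eqref{eq:R} we have
$\iota\theta^{-1}\cong L\otimes\iota$. Thus $\iota E_i\cong V_i$ for all $i$,
the functor $\iota$ induces a homomorphism $A\to B_{V,L}$, and the triangles
\eqref{eq:restrict} hold.

For $i<j$, the third term of \eqref{eq:restrict} is concentrated in degree $0$
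by Lemma \ref{lem:koszul}, and the first term vanishes if $j-4<i$. By induction
on $j$, the helix is geometric, and we obtain exact sequences
\[
0\to\Hom(E_i,E_{j-4})\xrightarrow{\ f\ }\Hom(E_i,E_j)\to\Hom(V_i,V_j)\to0 .
\]
For $i>j$ we have $\Hom(V_i,V_j)=\Ext^2(V_j,V_i)^*=0$. So $f$ is regular, with
$A/fA\cong B_{V,L}$, and in particular $A$ has cubic growth. To see that $f$ is
central, apply naturality of $f$ to the morphism $f_{E_j}$ itself. This gives
$f_{E_j}\circ f_{\theta E_j}=f_{E_j}\circ\theta(f_{E_j})$, and thus
$f_{\theta E_j}=\theta(f_{E_j})$ by injectivity. Given this identity,
naturality of $f$ says precisely that it commutes with every element of $A$.
\end{proof}

The \emph{mutation} of a K3 helix replaces each pair $(V_{j-1},V_j)$, for $j$ in
a given class modulo $4$, by $(K_1,V_{j-1})$. Since
$T_{K_1}T_{j-1}\cong T_{j-1}T_j$, the result is again a K3 helix. The inverse
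operation replaces $(V_{j-4},V_{j-3})$ by $(V_{j-3},K_2)$. These are the
restrictions of the usual mutations of a helix in $\cX$. We say that two
helices are \emph{mutation equivalent} if they are related by such operations
and a shift of the index.

\begin{prop}\label{prop:deform}
A K3 helix extends uniquely along any small deformation of the polarized
surface $(S,L)$. In particular, its deformation space is smooth of dimension
$19$, and its very general deformation has Picard rank $1$ and
$N(S,\alpha)=N$.
\end{prop}

\begin{proof}
The traceless part of $\sEnd(V_0)$ has no cohomology. This Azumaya algebra
therefore extends uniquely along any deformation of $S$, which extends $\alpha$
and $V_0$. For the other bundles, $\Ext^1(V_i,V_i)=0$, and the trace identifies
$\Ext^2(V_i,V_i)$ with $H^2(\sO_S)$. So $V_i$ extends, uniquely, as long as the
line bundle $\det\sHom(V_0,V_i)$ does. The class of that line bundle is the
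image of $\rk(V_0)v_i-\rk(V_i)v_0\in N\cap p^\perp$, and is proportional to
$c_1(L)$ by Lemma \ref{lem:lattice}.

The relation \eqref{eq:R} says that a certain Fourier--Mukai kernel, which is
defined over the whole family, is isomorphic to $\sO_\Delta$. This is an open
condition, because $\Ext^1(\sO_\Delta,\sO_\Delta)$ is built from $H^0(T_S)$ and
$H^1(\sO_S)$, and so vanishes. Finally, when $\rho=1$, the saturated sublattice
$N$ of $N(S,\alpha)$ has full rank.
\end{proof}

\section{Numerical helices}

In Picard rank $1$, a K3 helix is determined by its Mukai vectors. The
following argument is due to Mukai \cite{Mu}.

\begin{lem}\label{lem:stable}
Suppose $\rho=1$. For every root $v\in N(S,\alpha)$ of positive rank there is a
unique spherical bundle with Mukai vector $v$, and it is slope stable.
\end{lem}

\begin{proof}
By \cite{Yo}, there is a stable sheaf with Mukai vector $v$. It is rigid and
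torsion-free, and hence locally free. Now let $V$ be any spherical bundle with
$v(V)=v$. If $V$ is not slope semistable, let $F$ be its maximal destabilizing
subsheaf and $G=V/F$. Since $\Hom(F,G)=0$, Mukai's lemma shows that $F$ and $G$
are rigid, so that $v(F)^2\le-2$ and $v(G)^2\le-2$. We have the identity
\[
\frac{v^2}{\rk V}=\frac{v(F)^2}{\rk F}+\frac{v(G)^2}{\rk G}
-\frac{\rk F\,\rk G}{\rk V}\Bigl(\frac{v(F)}{\rk F}-\frac{v(G)}{\rk G}\Bigr)^2 .
\]
The last square is nonnegative because $\rho=1$, and this contradicts $v^2=-2$.

If $v=kw+jp$ with $w$ integral, then $2k$ divides $v^2$, so $k=\pm1$. Hence no
class of smaller positive rank has the same slope as $v$, and $V$ is stable.
Two stable bundles with Mukai vector $v$ have $\chi=2$, so there is a nonzero
map in one direction, which must be an isomorphism.
\end{proof}

By Lemma \ref{lem:koszul}, $V_{i+1}$ is a quotient of a power of $V_i$ and is not
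isomorphic to $V_i$. In Picard rank $1$ the slopes are therefore strictly
increasing. By Proposition \ref{prop:deform}, every K3 helix thus gives rise to
data of the following kind.

\begin{defn}
A \emph{numerical helix} consists of an even lattice $N$ of signature $(2,1)$, a
primitive isotropic vector $p$, and roots $(v_i)_{i\in\Z}$ of positive rank
$-\langle v_i,p\rangle$. We require that $\psi=(s_0s_1s_2s_3)^{-1}$ be unipotent
and fix $p$, that $v_{i+4}=\psi v_i$, and that the points $v_i/\rk(v_i)$ form a
strictly monotone sequence in the affine line $\{\rk=1\}/\Q p$.
\end{defn}

To obtain coordinates, choose a maximal even overlattice $N'\supset N$, and
write $p=rp'$ with $r>0$ and $p'$ primitive in $N'$. If
$\langle p',N'\rangle=d\Z$, then $N'+\Z p'/d$ is even, so $d=1$. Thus $N'$
splits off a hyperbolic plane containing $p'$, and we may take $N'=\Z^3$ with
\[
\langle(a,b,c),(a',b',c')\rangle=2nbb'-ac'-a'c,\qquad p'=(0,0,1).
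\]
By maximality, $n$ is squarefree. We call $b/a$ the slope of $(a,b,c)$, and
choose the sign of $b$ so that the slopes $\mu_i$ of the $v_i$ increase.

Identify the upper half plane $\bH$ with the set of isotropic lines spanned by
the vectors $\Omega_z=(1,z,nz^2)$. A root $v=(a,b,c)$ with $a>0$ satisfies
$ac=nb^2+1$, and
\[
\langle\Omega_z,v\rangle=-an(z-b/a)^2-1/a .
\]
This vanishes at the single point $b/a+i/(a\sqrt n)$ of $\bH$, which we call the
\emph{hole} of $v$. The reflection in $v$ acts on $\bH$ as the half-turn about
the hole,
\begin{equation}\label{eq:halfturn}
z\mapsto\frac ba-\frac1{na^2(z-b/a)}=\frac{nbz-c}{naz-nb}.
\end{equation}
Let $G_n$ be the Fricke group, generated by $\Gamma_0(n)$ and
$w_n:z\mapsto-1/nz$. The maps \eqref{eq:halfturn} are exactly the involutions
in the coset $w_n\Gamma_0(n)$. The stabilizer of $\infty$ in $G_n$ consists of
the integer translations, so $\psi$ acts as $z\mapsto z+m$ for some integer
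$m>0$.

Let $\Gamma\subset G_n$ be the group generated by the $s_i$. Set
$g_k=s_0s_1\cdots s_{k-1}$ and $c_k=g_k(\infty)$, so that $c_0=\infty$ and
$c_{k+4}=c_k$.

\begin{lem}\label{lem:quad}
We have $c_3<c_2<c_1$, and the ideal quadrilateral $P$ with vertices
$c_0,c_1,c_2,c_3$ is a fundamental domain for $\Gamma$. The orbifold
$\bH/\Gamma$ has genus $0$ and area $2\pi$. It has one cusp, of width $m$, and
four cone points, of order $2$, which are the images of the holes of
$v_0,\dots,v_3$.
\end{lem}

\begin{proof}
By \eqref{eq:halfturn}, $s_i$ exchanges $\infty$ and $\mu_i$, and exchanges the
real intervals on either side of $\mu_i$. Thus $c_1=\mu_0$ and
$c_2=s_0(\mu_1)<\mu_0$. Using $g_4=\psi^{-1}$, we also find $c_3=\mu_3-m$ and
$c_2=s_3(\mu_2)-m>c_3$.

The side from $c_k$ to $c_{k+1}$ is the image under $g_k$ of the vertical line
through the hole of $v_k$. It is therefore paired with itself by the half-turn
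$t_k=g_ks_kg_k^{-1}$, and the $t_k$ generate $\Gamma$. There is one cycle of
vertices, and its cycle transformation $t_3t_2t_1t_0=\psi^{-1}$ is parabolic.
The claims follow from Poincar\'e's polygon theorem.
\end{proof}

\begin{prop}\label{prop:groups}
We have $m(n+1)=12$ and $n\in\{1,2,3,5,11\}$. If $n>1$, then $\Gamma$ is
determined by $n$ and contains the reflection in every root of $N'$. If $n=1$,
then $\Gamma$ is determined up to conjugation by an integer translation, and
there is exactly one $\Gamma$-orbit of holes of $N'$ whose reflections are not
in $\Gamma$.
\end{prop}

\begin{proof}
Since $\Gamma$ has one cusp, so does $G_n$, and $[G_n:\Gamma]=m$. For squarefree
$n$, the cusps of $\Gamma_0(n)$ correspond to the divisors of $n$, so $n$ is $1$
or a prime. In either case $\bH/G_n$ has area $(n+1)\pi/6$, which gives
$m(n+1)=12$.

After compactification, $\bH/\Gamma\to\bH/G_n$ is a map $\P^1\to\P^1$ of degree
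$m$, totally ramified at the cusp. By Lemma \ref{lem:quad}, every nontrivial
element of finite order in $\Gamma$ is an involution in $w_n\Gamma_0(n)$. For
$n=11$ we have $\Gamma=G_{11}$. For $n=2,3,5$, we claim that the map is totally
ramified over a second, prescribed, point.
\begin{itemize}
\item The group $G_2$ has a cone point of order $4$. The involution fixing it is
a square, so lies in $\Gamma_0(2)$ and not in $\Gamma$. The ramification index
is thus $4=m$.
\item The group $G_3$ has a cone point of order $6$, and $\Gamma$ has no element
of order $3$. The ramification index is thus $3=m$, and $\Gamma$ contains the
involution fixing the point.
\item The group $\Gamma_0(5)$ contains involutions, and these are not in
$\Gamma$. Over their fixed points the ramification index is thus $2=m$.
\end{itemize}
In these cases the map is therefore the cyclic cover branched at two given
points. This determines $\Gamma$. Since the cover is unramified elsewhere,
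$\Gamma$ contains every reflection.

For $n=1$ we have $G_1=\PSL_2(\Z)$, and the $j$-invariant is a polynomial of
degree $6$ on $\bH/\Gamma$ with two triple zeros. Its remaining critical point is
simple, and must lie over $1728$. In a suitable coordinate, therefore,
$j=1728(1-u^2)^3$. This determines $\Gamma$ up to conjugacy in $G_1$, and the
translations represent all cosets of $\Gamma$. The holes are the points with
$j=1728$, and the exceptional orbit is the one with $u=0$.
\end{proof}

All five values of $n$ occur, as the following table shows.
\[
\begin{array}{cc|cccc|cc}
n&m&v_0&v_1&v_2&v_3&s_2s_3(\infty)&s_0s_1s_2(\infty)\\ \hline
1&6&(1,0,1)&(1,1,2)&(1,3,10)&(1,4,17)&2&-2\\
2&4&(1,0,1)&(1,1,3)&(1,2,9)&(1,3,19)&3/2&-1\\
3&3&(1,0,1)&(2,1,2)&(1,1,4)&(1,2,13)&2/3&-1\\
5&2&(1,0,1)&(3,1,2)&(2,1,3)&(1,1,6)&2/5&-1\\
11&1&(1,0,1)&(4,1,3)&(3,1,4)&(2,1,6)&3/11&-1/2
\end{array}
\]
Indeed, by \eqref{eq:halfturn}, $s_1$ takes the entry $s_2s_3(\infty)$ to $0$,
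which $s_0$ takes to $\infty$. So $s_0s_1s_2s_3$ acts as a translation. It takes
$\mu_3$ to the entry in the last column, which is $\mu_3-m$. The action on $\bH$
determines an isometry up to sign, and the product has determinant $1$, so it
is unipotent.

Let $N_0$ be the span of the $v_i$. In each row one checks that $N'/N_0$ is
cyclic of order $m$, generated by $p'$. The lattices between $N_0$ and $N'$ are
thus
\[
N_{n,r}=N_0+\Z rp',\qquad r\mid m.
\]
We refer to $N_{n,r}$, with $p=rp'$ and the above roots, as the
\emph{standard} numerical helix of type $(n,r)$. There are twelve of these.

\begin{thm}\label{thm:numerical}
Every numerical helix is mutation equivalent to a standard one. For a standard
helix, the interior of $P$ contains no hole of a root of $N_{n,r}$, unless
$(n,r)$ is $(1,1)$ or $(1,2)$. In those two cases it contains exactly one, at
the intersection of the diagonals.
\end{thm}

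\begin{proof}
By Proposition \ref{prop:groups}, we may assume that $\Gamma$ is the group given
by the table. The vertical rays above the holes of $v_0,\dots,v_3$ are
$\Gamma$-equivalent to half-sides of $P$. They thus project to four disjoint
simple arcs joining the cusp to the cone points, and $(s_0,\dots,s_3)$ is the
corresponding distinguished system of generators of the orbifold fundamental
group. Moving the base point around the cusp shifts the index. With the base
point fixed, any two distinguished systems are related by the action of the
braid group, whose generators act as mutations. So after mutation the $v_i$ are
those of the table, and then $N=N_{n,r}$ for some $r$.

A hole whose reflection lies in $\Gamma$ is not in the interior of a fundamental
domain. This settles the case $n>1$. For $n=1$, the vertices of $P$ are
$\infty,0,-1,-2$, and its diagonals meet at $-1+i$. This is the hole of the root
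$(1,-1,2)$, which must therefore represent the exceptional orbit. Since
$(1,-1,2)=2v_0-v_1+2p'$, it belongs to $N_{1,r}$ exactly when $r\mid2$.
\end{proof}

\section{Existence}

Fix a standard numerical helix, with lattice $N=N_{n,r}$. As $N$ has rank $3$,
it has a primitive embedding in the even unimodular lattice of signature
$(4,20)$, unique up to isometry, and $N^\perp$ contains a hyperbolic plane
\cite{Ni}. A point of the period domain of $N^\perp$ gives a Hodge structure on
the unimodular lattice, and thus on the K3 lattice $p^\perp/\Z p$. By
surjectivity of the period map, we obtain a twisted K3 surface $(S,\alpha)$ with
this Mukai lattice, with $p$ as the class of a point \cite{HS}. Away from a
countable union of hypersurfaces we have $N(S,\alpha)=N$, and we assume this
throughout the section.

The Picard group $(N\cap p^\perp)/\Z p$ is then generated by the image $H$ of a
vector $(0,1,*)$. We may take $H$ to be ample, and $H^2=2n$. Since $N$ has
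discriminant $2nr^2$, the class $\alpha$ has order $r$. A vector $(a,b,c)$ has
rank $ra$, so tensoring with $H$ acts on $\bH$ by $z\mapsto z+r$. We therefore
set $L=(m/r)H$, and let $V_i$ be the bundle attached to $v_i$ by Lemma
\ref{lem:stable}. Then $V_{i+4}\cong V_i\otimes L$, and the two sides of
\eqref{eq:R} act in the same way on $\tilde H(S,\alpha)$. The question is
whether they agree as functors.

We use Bridgeland's description of stability conditions on K3 surfaces
\cite{Br}; for its extension to twisted surfaces see \cite{HMS,BM}. Let
$\bH^\circ$ be the complement in $\bH$ of the holes of roots of $N$. The
\emph{slit} of a root is the vertical segment from its hole down to the real
axis, and we let $U\subset\bH^\circ$ be the complement of the slits. Let
$\mathfrak S$ be the space of stability conditions whose central charge is
$\GL_2^+(\R)$-equivalent to some $\langle\Omega_z,{-}\rangle$ with
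$z\in\bH^\circ$, taken modulo the universal cover of $\GL_2^+(\R)$. We need three
facts.
\begin{enumerate}
\item[(a)] The map $\mathfrak S\to\bH^\circ$ is a covering
\cite[Prop.~8.3]{Br}. It is equivariant for spherical twists and for tensoring
with line bundles.
\item[(b)] There is a continuous section $\sigma$ over $U$, whose image consists
exactly of the points of $\mathfrak S$ at which all $\sO_x$ are stable of the
same phase. At such a point, every stable object of class $p$ is a shift of
some $\sO_x$ \cite[\S\S10--11]{Br}.
\item[(c)] Let $V$ be a spherical bundle. As $z$ tends from the left to a general
point of its slit, $\sigma(z)$ tends to a stability condition in which $V$ and
$T_V\sO_x$ are the stable factors of $\sO_x$, for every $x$. As $z$ tends to it
from the right, the same holds with $V[2]$ and $T_V^{-1}\sO_x$
\cite[Thm.~12.1]{Br}.
\end{enumerate}
The two cases in (c) are Bridgeland's boundary types $(A^+)$ and $(A^-)$. They
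occur on the sides indicated because the heart of $\sigma(z)$ contains $V$ to the
left of the slit and $V[1]$ to the right.

Stability is an open condition, uniformly in $x$ \cite[\S9]{Br}. So (b) and (c)
imply that
\begin{equation}\label{eq:cross}
\sigma(z)=T_V\,\sigma(s_{v(V)}z)
\end{equation}
for $z$ immediately to the left of a general point of the slit of $V$.

\begin{thm}\label{thm:existence}
The bundles $V_i$ form a K3 helix if and only if $(n,r)$ is neither $(1,1)$ nor
$(1,2)$.
\end{thm}

\begin{proof}
For $0\le k\le4$, let $\Phi_k=T_0\cdots T_{k-1}$, and define a section of
$\mathfrak S$ over $g_kU$ by
\[
\sigma_k(z)=\Phi_k\,\sigma(g_k^{-1}z).
\]
The quadrilateral $g_k^{-1}P$ is the one attached by Lemma \ref{lem:quad} to
$(v_k,\dots,v_{k+3})$. It has a vertex at $\infty$, and its right-hand side is
the vertical line through the hole of $v_k$. By \eqref{eq:cross}, $\sigma_k$ and
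$\sigma_{k+1}$ therefore agree at some interior points of $P$ arbitrarily close
to the side from $c_k$ to $c_{k+1}$.

Suppose first that $(n,r)$ is not one of the two exceptions. By Theorem
\ref{thm:numerical}, the interior $P^\circ$ contains no hole. If a point of
$g_k^{-1}P^\circ$ lay on a slit, then the hole above it would also lie in
$g_k^{-1}P^\circ$. Hence every $\sigma_k$ is defined on all of the connected set
$P^\circ$, and (a) shows that $\sigma_0=\sigma_1=\cdots=\sigma_4$ there.

Fix $z\in P^\circ$. Then the objects $\Phi_k\sO_x$ are $\sigma(z)$-stable for
all $k$, with phases $\phi_k$ independent of $x$. By (b), $\Phi_4$ takes points
to shifts of points, so is a shift of an autoequivalence of $\coh(S,\alpha)$. It
acts on $\tilde H(S,\alpha)$ as ${-}\otimes L^{-1}$, and thus
\[
\Phi_4\cong({-}\otimes L^{-1})[2l]
\]
for some integer $l$. The natural map $\sO_x\to T_k\sO_x$ is nonzero, since
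$\sO_x$ is not a summand of a bundle. So there is a nonzero map between the
nonisomorphic stable objects $\Phi_k\sO_x$ and $\Phi_{k+1}\sO_x$. This gives
$\phi_k<\phi_{k+1}$, and hence $l\ge1$. On the other hand,
$T_1T_2T_3V_4\cong V_0[2l+1]$ lies in $D^{\ge-3}$, so $l\le1$. This proves
\eqref{eq:R}.

Now suppose that $(n,r)$ is $(1,1)$ or $(1,2)$. Let $w$ be the hole in $P^\circ$
and $W$ the corresponding bundle. The diagonals cut $P$ into four triangles
$\Delta_k$, with vertices $w,c_k,c_{k+1}$. The section $\sigma_k$ is defined on
$P^\circ$ except along the half-diagonal from $w$ to $c_{k+2}$. It is thus
continuous across the common side of $\Delta_{k-1}$ and $\Delta_k$, and it
agrees with $\sigma_{k+1}$ on the interior of $\Delta_k$. If \eqref{eq:R} held,
then (b) would give $\sigma_4=\sigma_0$. The $\sigma_k$ would then glue to a
continuous section over $P^\circ\setminus\{w\}$, which by (a) would extend
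$\sigma$ across the slit of $W$. But by (c), $W$ has the same phase as $\sO_x$
in the limit from the left, while $W[2]$ does in the limit from the right. This
is a contradiction.
\end{proof}

\begin{rem}
The failure for $(1,1)$ can be seen directly. Here $S$ is a double plane, and
the bundles are $\sO,\sO(1),\sO(3),\sO(4)$. Sections of $\sO(1)$ and $\sO(2)$
come from the plane, so their products do not span $H^0(\sO(3))$. The hole inside
$P$ accounts for the omitted bundles $\sO(2)$ and $\sO(5)$. For $r=3$ and $r=6$,
their Mukai vectors are no longer in the lattice.
\end{rem}

\section{Classification}

We say that two minifolds with anticanonical K3 surfaces belong to the same
\emph{family} if their K3 helices are joined by a chain of deformations and
mutation equivalences.

\begin{thm}\label{thm:main}
Noncommutative minifolds with an anticanonical K3 surface form exactly ten
families, corresponding to the standard numerical helices of types
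\[
(n,r)=(1,3),\ (1,6),\ (2,1),\ (2,2),\ (2,4),\ (3,1),\ (3,3),\ (5,1),\ (5,2),\
(11,1).
\]
The pairs $(\cX,f)$ with any one of these numerical helices have a smooth
connected moduli space of dimension $19$. For the very general pair, the Picard
group of $S$ is generated by a class $H$ with $H^2=2n$, the class $\alpha$ has
order $r$, and $L=\frac{12}{(n+1)r}H$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:dictionary}, we may work with K3 helices. By Theorem
\ref{thm:numerical}, any K3 helix can be mutated to one with a standard numerical
helix, and by Proposition \ref{prop:deform} it can then be deformed so that
$N(S,\alpha)=N$. Lemma \ref{lem:stable} and Theorem \ref{thm:existence} show that
the types which occur are exactly the ten listed. The degree $L^2$ is unchanged
by deformation and mutation, and it takes ten different values on these types,
so they lie in different families. Smoothness and dimension come from
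Proposition \ref{prop:deform}.

It remains to show that two K3 helices with the same standard numerical helix
are deformation equivalent. We may assume that both have Picard rank $1$. Since
the embedding of $N$ is unique, they give two points of the period domain of
$N^\perp$. The isometry which is $-1$ on a hyperbolic plane in $N^\perp$, and
$1$ on its complement, exchanges the two components of that domain. So we may
assume that the points lie in the same component, and join them by a path
avoiding the countably many hypersurfaces where $N(S,\alpha)\ne N$.

At each point of the path, Theorem \ref{thm:existence} provides a K3 helix with
the given Mukai vectors. It is unique, by the Torelli theorem and Lemma
\ref{lem:stable}. By Proposition \ref{prop:deform} and the local Torelli
theorem, it extends to a neighborhood of the point. Finitely many such
neighborhoods cover the path, and uniqueness shows that they form a chain of
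deformations.
\end{proof}

\begin{cor}
The minifolds with $\dim\Hom(E_i,E_j)=\binom{j-i+3}3$ for $i\le j$ and an
anticanonical K3 surface lie in exactly three families, with $L^2=64$, $16$ and
$4$.
\end{cor}

\begin{proof}
The dimensions determine the lattice $N_0$, whose discriminant $2nm^2$ is $72$,
$64$, $54$, $40$, $22$ for $n=1,2,3,5,11$ respectively. The three standard
helices with $n=2$ have $\chi(V_i,V_j)=2(j-i)^2+2$, and by \eqref{eq:restrict}
this gives the stated dimensions.
\end{proof}

Although the minifolds were constructed without reference to any commutative
threefold, there is always one underneath.

\begin{thm}\label{thm:center}
Let $f$ be an anticanonical K3 surface in a noncommutative minifold $\cX$. Then
$A$ is finite over its center $R$, and $Z=\Proj R$ is a Gorenstein Fano threefold
with isolated canonical singularities, which contains $S$ as an anticanonical
divisor with $-K_Z|_S=L$. There is a sheaf of orders $\mathcal A$ on $Z$ with
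$\cX\cong D^b(\coh\mathcal A)$. It is Azumaya on the smooth locus of $Z$, and its
Brauer class restricts to $\alpha$. If $S$ has Picard rank $1$, that class has
order exactly $r$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:lattice} and Proposition \ref{prop:lift}, $R/fR$ is the section
ring of $(S,L)$, and $A$ is finite over $R$ by Nakayama's lemma. The section ring
is a normal Gorenstein domain with $a$-invariant $0$. Hence $R$ is a normal
Gorenstein domain with $a$-invariant $-1$. The sheaf $\sO_Z(1)$ is invertible
along $S$, since all large powers of $L$ are globally generated, and it is
trivialized by $f$ elsewhere. So $-K_Z=S$ is an ample Cartier divisor. As $S$ is
smooth, $Z$ is smooth along $S$, and has only finitely many singular points.

Let $\mathcal A$ be the sheaf associated to $A$, so that
$\qgr A\cong\coh\mathcal A$ and $\mathcal A|_S=\sEnd(V)$. By Lemma
\ref{lem:koszul} and Serre duality, $\Ext^1(V,V\otimes L^k)=0$ for every $k$.
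Thus $A/fA$, and with it $A$, is a maximal Cohen--Macaulay module over its
center. In particular, $\mathcal A$ is locally free on the smooth locus, where it
can only fail to be Azumaya along a divisor. The closure of such a divisor would
miss the ample divisor $S$, so there is none.

The trace form $A\to\Hom_R(A,R)$ is now a map of reflexive modules which is an
isomorphism in codimension $1$, so is an isomorphism. A symmetric
Cohen--Macaulay order of finite global dimension is homologically homogeneous
\cite{IR}, and in characteristic $0$ the center of such an order has rational
singularities \cite{SV}. Rational Gorenstein singularities are canonical.

Finally, the idempotents of $A_0$ show that the index of the Brauer class
divides the rank of every $V_i$. These ranks have greatest common divisor $r$.
When $S$ has Picard rank $1$, the restriction $\alpha$ already has order $r$.
\end{proof}

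A smooth Fano threefold has trivial Brauer group, so for $r>1$ the very general
$Z$ is necessarily singular.

\begin{eg}
The threefolds $\P^3$, the quadric, $V_5$ and $V_{22}$ have full exceptional
collections of four vector bundles (see the references in \cite{GKMS}), and these
generate geometric helices \cite{BP}. Comparing anticanonical degrees, we see
that they lie in the four families with $r=1$. A generic graded Clifford algebra
on four generators gives an order on an Artin--Mumford quartic double solid
\cite{IK}. A general quadric in its four central generators cuts out a smooth
twisted K3 surface with $L^2=16$, so this lies in the family $(2,2)$.
\end{eg}

\begin{eg}
In the families $(1,6)$, $(2,4)$ and $(3,3)$ we have $L=H$. The very general $S$
is then a sextic double plane, a quartic surface, or the intersection of a quadric
and a cubic. Its section ring is a complete intersection, so $R$ is a complete
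intersection of the same degrees with one more generator. We thus obtain sextic
double solids, quartic threefolds, and intersections of a quadric and a cubic in
$\P^5$, whose smooth loci carry Brauer classes of order $6$, $4$ and $3$
respectively. In each case, the class is represented by an order whose derived
category has a full exceptional collection of length four. For the quartic, the
collection has the Euler form of $\P^3$, and for the intersection it has that of
the quadric. For the double solid, the Euler form is
\[
\begin{pmatrix}1&3&11&18\\0&1&6&11\\0&0&1&3\\0&0&0&1\end{pmatrix}.
\]
\end{eg}

\begin{rem}
Since $\dim R_1=L^2/2+3$, forgetting $f$ leaves $17-L^2/2$ parameters for the
minifold itself, with automorphisms counted negatively. For $\P^3$, the quadric,
$V_5$ and $V_{22}$ this gives the familiar values $-15$, $-10$, $-3$ and $6$. For
the six families with $r>1$ it gives $9$, $12$, $13$, $14$, $15$ and $16$. We
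expect, but have not proved, that the general $Z$ in these families has only
nodes. The Brauer class would then extend to a resolution of $Z$, as it does in
the example of Artin and Mumford.
\end{rem}

\end{document}
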